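\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{propW}{(W)}
\newtheorem*{propMSA}{(MSA)}
\newtheorem*{propHC}{(HC)}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\D{\mathcal D}
\newcommand\Db{\mathbf D}
\newcommand\X{\mathcal X}
\newcommand\M{\mathcal M}
\newcommand\Ec{\mathcal E}
\newcommand\e{\mathrm e}
\newcommand\di{\,\mathrm d}
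\newcommand\eps{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\DL{\Xi^{\mathrm{DL}}}
\newcommand\DD{\Xi^{\mathrm{DD}}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Diffusive lower bounds for random Landau Hamiltonians]
{Diffusive lower bounds for random Landau Hamiltonians at arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every magnetic field and every disorder strength, the random
Landau Hamiltonian has a dynamically delocalized energy in all but finitely many
Landau bands, and that transport at any such energy is at least diffusive: the
moment of order $p$ grows at least like $T^{\frac p2-1-\eps}$. Hence the local
transport exponent is at least $\frac12$, its predicted value. The best earlier
bound was $\frac14$, and delocalization was known only for weak disorder. An
example shows that finitely many bands have to be excluded.
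\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to prove that random Landau Hamiltonians carry
transport at the diffusive rate, whatever the strength of the disorder. We show
that near every sufficiently high Landau level, shifted by the mean of the
potential, there is an energy $E$ whose local transport exponent satisfies
$\beta(E)\ge\frac12$. When the Landau bands are disjoint, each of them contains
such an energy.

The theory of the integer quantum Hall effect makes two predictions about these
energies. The first is that the states at a transition between Hall plateaus
diffuse, while the localization length diverges with an exponent $\nu$ as the
transition is approached. A wave packet spread over a fixed energy interval
should then have high moments of size $T^{\frac p2-\frac1{2\nu}}$ (see
\cite{SMG,SMK} for $p=2$), so that $\beta(E)=\frac12$. The second, due to
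Khmelnitskii \cite{Kh} and Laughlin \cite{La}, is that strong disorder does not
destroy the delocalized states but pushes them up in energy.

Divergence of a localization length at a jump of the Hall conductance was proved
on the lattice by Bellissard, van Elst and Schulz-Baldes \cite{BES} and by
Aizenman and Graf \cite{AG}. The first result on transport is due to Germinet,
Klein and Schenker \cite{GKS1}. Assuming that the Landau bands are disjoint, they
found in each band an energy with $\beta(E)\ge\frac14$, at which the moment of
order $p$ is at least $CT^{\frac p4-6}$. In \cite{GKS2} they allowed the gaps to
close, and treated the first $N$ Landau levels for distributions sufficiently
concentrated near zero, depending on $N$. Unbounded couplings at small disorder
were treated in \cite{GKM}. The method has since been applied to Delone
potentials \cite{RM}, to twisted bilayer graphene \cite{BOV}, and by Panati,
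Rojas-Molina and Rossi \cite{PRR} to lattice Chern insulators, where
delocalization is also found at some point of a path along which the disorder
increases. The rate in these works comes from the dichotomy of Germinet and Klein
\cite{GK3}: in dimension $d$, either $\beta(E)=0$ or $\beta(E)\ge\frac1{2d}$. We
know of no improvement of the exponent $\frac14$, and of no proof of
delocalization for a given random Landau Hamiltonian at an arbitrary given
coupling.

Our proof has three ingredients.

(1) A sharper dichotomy: either $\beta(E)=0$ or $\beta(E)\ge\frac12$
(Theorem~\ref{thmrate}). As in \cite{GK3}, we start the multiscale analysis from
the assumption that transport is slow. In a square of side $L$ the level spacing
is $L^{-2}$, so the dynamics should decide localization at times just above
$L^2$. At such times slow transport only makes the escape amplitude a small
negative power of $L$, which is far too large for the multiscale analysis. The
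new step, Lemma~\ref{lemboost}, turns this small power into an arbitrarily large
one, at the cost of a constant factor in $L$.

(2) Localization between high Landau levels at fixed disorder
(Theorem~\ref{thmhigh}). A large cyclotron orbit averages the potential, so at
high energy the disorder is effectively weak. For decaying potentials this is
behind the shrinking of the eigenvalue clusters studied in \cite{KP,PRV}. For a
random potential the averaging fails somewhere, and the spectral gaps may all be
closed. We show that it holds with high probability in a large square, by the
noncommutative Khintchine inequality. That inequality was applied to the Anderson
model by Black, Drogin and Hern\'andez \cite{BDH}.

(3) The constancy of the Hall conductance on connected components of the region
of localization, which we take from \cite{GKS2}. It is used as in that paper, by
switching off the disorder along a path of localized energies.

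We do not prove the upper bound $\beta(E)\le\frac12$, nor that there is only one
delocalized energy per band. Our estimate has $1+\eps$ in place of the predicted
$\frac1{2\nu}$, and gives growth only for $p>2$.

Section~\ref{sectresult} contains the model and the results; the main one is
Theorem~\ref{thmmain}. The dichotomy is proved in Section~\ref{sectrate}. In
Section~\ref{sectmsa} we derive a criterion for localization with controlled
constants. It is applied to high Landau levels in Section~\ref{secthigh}, and in
Section~\ref{sectlow} to an example in which the low Landau bands are completely
localized.

\begin{notation}
We set $\la x\ra=(1+|x|^2)^{1/2}$. The open square with center $x$ and side $L$
is $\Lambda_L(x)$, its characteristic function is $\chi_{x,L}$, and
$$\Lambda_L=\Lambda_L(0),\qquad \chi_x=\chi_{x,1},\qquad P_L=\chi_{0,L},\qquad
\bar P_L=1-P_L .$$
The Hilbert-Schmidt norm is $\norm{\cdot}_2$, and $C^\infty_{c,+}(I)$ is the set
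of nonnegative smooth functions with compact support in $I$. Unnumbered constants
$C,c>0$ may change from line to line.
\end{notation}

\section{Model and results}\label{sectresult}

The model is that of \cite{GKS1}. For $B>0$ and $\lambda>0$ let
\begin{equation}
H=H_{B,\lambda,\omega}=H_B+\lambda V_\omega\quad\text{on }\mathrm L^2(\R^2),
\qquad V_\omega=\sum_{j\in\Z^2}\omega_ju_j ,
\end{equation}
where $H_B=\Db^2$, $\Db=(D_1,D_2)=-i\nabla-\mathbf A$,
$\mathbf A=\frac B2(x_2,-x_1)$, and $u_j=u(\cdot-j)$. The function $u$ is
measurable, with $u^-\chi_{0,\eps_u}\le u\le u^+\chi_{0,\delta_u}$ for some
positive constants, and is normalized so that $W=\sum_ju_j$ has
$\norm W_\infty=1$. The $\omega_j$ are independent and identically distributed,
with a bounded density $\rho$ supported in $[-M_1,M_2]$, where $M_1,M_2\ge0$. We
put
$$\bar u=\int u\in\,]0,1],\qquad \bar\omega=\E\,\omega_0,\qquad
\bar v=\bar\omega\bar u\in\,]-M_1,M_2[ .$$

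The magnetic translations
$(U_a\psi)(x)=\e^{-i\frac B2(x_2a_1-x_1a_2)}\psi(x-a)$ commute with $\Db$, and
for $a\in\Z^2$ conjugation by $U_a$ shifts $\omega$. We refer to this as
covariance. The spectrum of $H_B$ consists of the Landau levels $B_n=(2n-1)B$,
$n\ge1$. Their eigenprojections $\Pi_n$ have kernels equal to $\frac B{2\pi}$ on
the diagonal. The almost sure spectrum $\Sigma_{B,\lambda}$ of $H$ lies in the
union of the Landau bands $\mathcal B_n=[B_n-\lambda M_1,B_n+\lambda M_2]$, and
these are disjoint if
\begin{equation}\label{gapcond}
\lambda(M_1+M_2)<2B .
\end{equation}
For $p>0$ and $\X\in C^\infty_{c,+}(\R)$, transport is measured by
\begin{equation}
\M(p,\X,T)=\frac1T\int_0^\infty\e^{-t/T}\,
\E\,\norm{\la x\ra^{p/2}\e^{-itH}\X(H)\chi_0}_2^2\di t .
\end{equation}

\begin{theorem}\label{thmmain}
Let $B>0$ and $\lambda>0$ be arbitrary. There is $n_0\in\N$, with $n_0=1$ if
\eqref{gapcond} holds, such that each band $\mathcal B_n$, $n\ge n_0$, contains
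an energy $E_n$ with the following property. If $\X\in C^\infty_{c,+}(\R)$ equals
$1$ near $E_n$, $p>0$ and $\eps>0$, then
\begin{equation}\label{growth}
\M(p,\X,T)\ge C_{p,\X,\eps}\,T^{\frac p2-1-\eps}\quad\text{for all }T\ge1,
\end{equation}
with $C_{p,\X,\eps}>0$. Moreover, $E_n-B_n\to\lambda\bar v$ as $n\to\infty$.
\end{theorem}

The local transport exponents of \cite{GK3} are
$$\beta(p,E)=\inf_{I\ni E}\ \sup_{\X\in C^\infty_{c,+}(I)}\ \liminf_{T\to\infty}
\frac{\log_+\M(p,\X,T)}{p\log T},\qquad \beta(E)=\sup_{p>0}\beta(p,E),$$
where $I$ runs over open intervals. The region of dynamical localization
$\DL_{B,\lambda}=\{E;\ \beta(E)=0\}$ is open and contains
$\R\setminus\Sigma_{B,\lambda}$. Its complement $\DD_{B,\lambda}$ is the region
of dynamical delocalization. We set $\DL_{B,0}=\R\setminus\sigma(H_B)$.
Theorem~\ref{thmmain} splits into a statement on the rate of transport and a
statement on where it occurs.

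\begin{theorem}\label{thmrate}
Let $B,\lambda>0$ and $E\in\DD_{B,\lambda}$. Then \eqref{growth} holds for all
$p,\eps>0$ and all $\X\in C^\infty_{c,+}(\R)$ equal to $1$ near $E$. In
particular,
$$\beta(p,E)\ge\frac12-\frac1p\qquad\text{and}\qquad\beta(E)\ge\frac12 .$$
\end{theorem}

\begin{theorem}\label{thmhigh}
Let $B,\lambda>0$ and $c_n=B_n+\lambda\bar v$. There is a positive sequence
$\eps_n\to0$ such that for all large $n$:
\begin{enumerate}
\item[(i)] $[c_n+\eps_n,c_{n+1}-\eps_n]\subset\DL_{B,\lambda}$, and the Hall
conductance equals $n$ on this interval;
\item[(ii)] the interval $I_n=[c_n-\eps_{n-1},c_n+\eps_n]$ meets
$\DD_{B,\lambda}$.
\end{enumerate}
If $\bar\omega=0$ we may take $\eps_n=n^{-\alpha}$ for any
$\alpha\in\,]0,\frac14[$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
For large $n$ we have $I_n\subset\mathcal B_n$, and we pick
$E_n\in I_n\cap\DD_{B,\lambda}$. Under \eqref{gapcond} the remaining bands also
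meet $\DD_{B,\lambda}$, by \cite[Theorem~2.2]{GKS1}. Now apply
Theorem~\ref{thmrate}.
\end{proof}

A dynamical mobility edge is a point of $\DD_{B,\lambda}$ in the closure of
$\DL_{B,\lambda}\cap\Sigma_{B,\lambda}$. The next result applies, for instance,
whenever $\supp\rho$ is an interval.

\begin{corollary}\label{coredge}
Suppose $\bar\omega$ is an interior point of $\supp\rho$. Then for all
$B,\lambda>0$ and all large $n$, the smallest and the largest points of
$I_n\cap\DD_{B,\lambda}$ (which may coincide) are dynamical mobility edges. In
particular, there are infinitely many dynamical mobility edges.
\end{corollary}

One might hope that $n_0=1$ even without \eqref{gapcond}. This is false.

\begin{theorem}\label{thmlow}
There are $u$, $\rho$, $\lambda$ as above, with $M_2=0$, and $b>0$, such that
$]-\infty,b]\subset\DL_{B,\lambda}$ for all $B\in\,]0,b]$. Hence, given $N$, the
bands $\mathcal B_1,\dots,\mathcal B_N$ contain no delocalized energy if
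$B\le b/(2N-1)$.
\end{theorem}

\section{The rate of dynamical delocalization}\label{sectrate}

In this section we prove Theorem~\ref{thmrate}. We use the finite volume
operators $H_L$ on $\mathrm L^2(\Lambda_L)$ constructed in
\cite[Section~4]{GKS1}, with $L\in\mathbb L=6L_B\N$ for a certain $L_B\ge1$. They
agree with $H$ away from the boundary: there is $\varrho>0$ such that
multiplication by a function in $C^\infty_c(\Lambda_{L-\varrho})$ maps each of
$\D(H)$, $\D(H_L)$ into the other, and $H_L=H$ on the resulting functions. Let
$\Gamma_L=P_{L-1}-P_{L-3}$. We need two known facts, valid for all $B,\lambda>0$.

\begin{propW}
Given $E\in\R$ and $q\in\,]0,1[$, there is $C$ such that
$$\P\{\dist(E,\sigma(H_L))<\eta\}\le C\eta^qL^2$$
for all small $\eta>0$ and all large $L\in\mathbb L$ \cite[Section~4]{GKS1}.
\end{propW}

\begin{propMSA}
We have $E\in\DL_{B,\lambda}$ if, for every $\theta>0$,
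\begin{equation}\label{suitable}
\limsup_{L\to\infty,\ L\in\mathbb L}
\P\bigl\{E\notin\sigma(H_L),\ \norm{\Gamma_L(H_L-E)^{-1}P_{L/3}}\le
L^{-\theta}\bigr\}=1 .
\end{equation}
\emph{(See \cite[Theorem~3.4 and Corollary~3.10]{GK1} and
\cite[Theorem~4.2]{GK3}. Their hypotheses are verified for this model in
\cite[Section~4]{GKS1}.)}
\end{propMSA}

For $r>0$ and $r'\ge r+1$ we fix a smooth $\Phi_{r,r'}\colon\R^2\to[0,1]$, equal
to $1$ on $\Lambda_r$ and supported in $\Lambda_{r'}$, whose derivatives of order
$k\le3$ are bounded by an absolute constant times $(r'-r)^{-k}$. If $w$ is real,
smooth and bounded with its first two derivatives, integration by parts gives
\begin{equation}\label{parts}
\int w|\Db\psi|^2=\re\la w\psi,H_B\psi\ra+\tfrac12\int(\Delta w)|\psi|^2,
\qquad\psi\in\D(H_B).
\end{equation}
Since $[H,\Phi]=-2i\nabla\Phi\cdot\Db-\Delta\Phi$, the choice
$w=|\nabla\Phi_{r,r'}|^2$ yields
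\begin{equation}\label{cacc}
\norm{[H,\Phi_{r,r'}]\psi}^2\le\frac C{(r'-r)^2}\,\norm{\chi\psi}
\bigl(\norm{\chi\psi}+\norm{\chi H_B\psi}\bigr),\qquad\chi=P_{r'}-P_r,
\end{equation}
with an absolute constant $C$.

Fix $B$, $\lambda$, $E$. We work with the semigroup of contractions
$$G_s=\e^{-sh^2},\qquad h=H-E,\quad s\ge0 .$$
Given $\gamma\in\,]0,\frac1{10}[$ and $T\ge1$, we set
\begin{equation}\label{scales}
\ell=T^{\frac12-2\gamma},\qquad S=T^{2-2\gamma},\qquad F_k=P_{k\ell},\qquad
\bar F_k=1-F_k\quad(k\in\N).
\end{equation}
Constants in this section do not depend on $T$ or $\omega$. For small $s$,
locality of $G_s$ follows from the method of exponential weights (cf.\
\cite{Da}).

\begin{lemma}\label{lemshort}
$\norm{\bar F_{k+1}G_sF_k}\le\e^{Cs-\ell}$ for all $k\in\N$ and $s\ge0$.
\end{lemma}

\begin{proof}
The bounded function $\varphi(x)=\ell(1-\Phi_{k,k+1}(x/\ell))$ vanishes on
$\Lambda_{k\ell}$, equals $\ell$ outside $\Lambda_{(k+1)\ell}$, and has
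$|\nabla\varphi|+|\Delta\varphi|\le C$. We have
$\e^{\pm\varphi}h\e^{\mp\varphi}=h+Y_\pm$ with
$Y_\pm=\pm2i\nabla\varphi\cdot\Db\pm\Delta\varphi-|\nabla\varphi|^2$, and
$\norm{Y_\pm f}\le\frac14\norm{hf}+C\norm f$. Thus $f_s=\e^\varphi G_sf$ satisfies
$$\tfrac12\tfrac{\mathrm d}{\mathrm ds}\norm{f_s}^2
=-\re\la(h+Y_-)f_s,(h+Y_+)f_s\ra\le C\norm{f_s}^2\qquad(s>0).$$
So $\norm{\e^\varphi G_s\e^{-\varphi}}\le\e^{Cs}$, and the lemma follows.
\end{proof}

Slow transport gives a weak form of locality up to $s=S$.

\begin{lemma}\label{lemweak}
Let $p>2$, $\eps>0$, $(2p+2)\gamma\le\eps$, and let $\X\in C^\infty_{c,+}(\R)$
equal $1$ near $E$. Suppose that
\begin{equation}\label{slow}
\M(p,\X,T)\le T^{\frac p2-1-\eps}\quad\text{along a sequence }T\to\infty .
\end{equation}
Then for each fixed $K\in\N$ the probability of the event
\begin{equation}\label{weak}
\norm{\bar F_{k+2}G_sF_k}\le T^{-2\gamma}\quad
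\text{for all }0\le s\le S\text{ and }1\le k\le K-2
\end{equation}
tends to $1$ along this sequence.
\end{lemma}

\begin{proof}
Let $b_k(t)=\norm{\bar F_{k+1}\e^{-itH}\X(H)F_k}$ for $k\le K$. We bound this
norm by the Hilbert-Schmidt norm, decompose into unit squares and use covariance;
for negative times we first take adjoints. For $t\ge0$ and large $T$ this gives
\begin{align*}
\E\,b_k(\pm t)^2&\le C_K\ell^2\sum_{z\in\Z^2,\ |z|\ge\ell/4}
\E\,\norm{\chi_z\e^{-itH}\X(H)\chi_0}_2^2\\
&\le C_K\ell^{2-p}\,\E\,\norm{\la x\ra^{p/2}\e^{-itH}\X(H)\chi_0}_2^2 .
\end{align*}
Therefore $Z=\sum_{k\le K}\frac1T\int_{-2T}^{2T}b_k(t)^2\di t$ satisfies, along
the sequence,
$$\E Z\le C_K\ell^{2-p}\M(p,\X,T)\le C_KT^{2\gamma(p-2)-\eps}\le
C_KT^{-6\gamma}.$$
So it suffices to show that $Z\le T^{-5\gamma}$ implies \eqref{weak} for large
$T$.

Write $\e^{-itH}\X(H)^2=\e^{-i(t+t')H}\X(H)\,(F_{k+1}+\bar F_{k+1})\,
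\e^{it'H}\X(H)$ and average over $t'\in[0,T]$. For $|t|\le T$ and $k\le K-2$ we
get
\begin{equation}\label{allt}
\norm{\bar F_{k+2}\e^{-itH}\X(H)^2F_k}\le\frac{\norm\X_\infty}T\int_0^T
\bigl(b_{k+1}(t+t')+b_k(-t')\bigr)\di t'\le CT^{-\frac52\gamma}.
\end{equation}
Let $T^\gamma\le s\le S$. Since $\X=1$ near $E$, we have
$\norm{G_s(1-\X(H)^2)}\le C\e^{-cT^\gamma}$. In the formula
$G_s=(4\pi s)^{-1/2}\int\e^{-t^2/4s}\e^{-ith}\di t$, the times $|t|>T$ have total
weight at most $2\e^{-T^{2\gamma}/4}$. Thus \eqref{allt} gives the bound in
\eqref{weak} for these $s$. For $s\le T^\gamma$ it follows from
Lemma~\ref{lemshort}, because $T^\gamma=o(\ell)$.
\end{proof}

The next lemma is deterministic. It shows that weak locality improves itself.

\begin{lemma}\label{lemboost}
Given $\gamma$ and $\theta'>0$, there is an integer $D\ge2$ such that, for all
large $T$, the bound \eqref{weak} with $K=2D$ implies
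\begin{equation}\label{strong}
\norm{\bar F_{2D}G_sF_D}\le T^{-\theta'}\quad\text{for all }0\le s\le S .
\end{equation}
\end{lemma}

\begin{proof}
Assume \eqref{weak}, with $K$ to be chosen. For $r\in\N$ let
$$a(s,r)=\sup\bigl\{\norm{\bar F_{k+r}G_{s'}F_k};\ 0\le s'\le s,\
1\le k\le K-r\bigr\},$$
with $\sup\emptyset=0$. Then $a(S,2)\le\delta:=T^{-2\gamma}$. We claim that for
$m,r,d\in\N$ and $ms\le S$,
\begin{equation}\label{recursion}
a(ms,r+2d+2)\le m\delta\,a(ms,r)+2m\,a(s,d).
\end{equation}
Let $A=G_{s'}$ with $s'\le s$, let $j=k+r+d$, and suppose $j+d+2\le K$. Since
$F_jF_k=F_k$ and $\bar F_{j+d+2}F_j=0$,
\begin{equation}\label{duhamel}
\bar F_{j+d+2}A^mF_k=\bar F_{j+d+2}[A^m,F_j]F_k
=\sum_{i=0}^{m-1}\bar F_{j+d+2}A^{m-1-i}\,Y\,A^iF_k ,
\end{equation}
where $Y=[A,F_j]=\bar F_jAF_j-F_jA\bar F_j$ has norm at most $1$. Both
$\bar F_{j+d}Y=\bar F_{j+d}AF_j$ and $YF_{j-d}=\bar F_jAF_{j-d}$ have norm at
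most $a(s,d)$. Hence $\norm{Y-F_{j+d}Y\bar F_{j-d}}\le2a(s,d)$, and each term in
\eqref{duhamel} is bounded by
$$\norm{\bar F_{j+d+2}A^{m-1-i}F_{j+d}}\,\norm{\bar F_{k+r}A^iF_k}+2a(s,d)
\le\delta\,a(ms,r)+2a(s,d).$$
This proves \eqref{recursion}.

Take $m=\lceil T^\gamma\rceil$, so that $m\delta\le2T^{-\gamma}\le\frac12$ for
large $T$. Applying \eqref{recursion} $N$ times, starting from $r=2$, gives
\begin{equation}\label{onestep}
a\bigl(ms,\,2+N(2d+2)\bigr)\le(m\delta)^N+4m\,a(s,d).
\end{equation}
Let $J=\lceil2/\gamma\rceil$, $s_i=Sm^{i-J}$, $d_0=1$ and
$d_{i+1}=2+N(2d_i+2)$. Then $s_0\le1$, so $a(s_0,d_0)\le\e^{C-\ell}$ by
Lemma~\ref{lemshort}. After $J$ applications of \eqref{onestep},
$$a(S,d_J)\le(4m)^J\bigl(\e^{C-\ell}+(2T^{-\gamma})^N\bigr).$$
Choose $N>J+\theta'/\gamma$. Then the right side is at most $T^{-\theta'}$ for
large $T$. The integer $D=d_J$ depends only on $\gamma$ and $\theta'$, and we
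take $K=2D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmrate}]
Since $E\in\Sigma_{B,\lambda}$, covariance gives
$\M(p,\X,T)\ge\E\norm{\X(H)\chi_0}_2^2>0$. This settles \eqref{growth} for
$p\le2$, and for $T$ in a bounded set. It remains to show that for $p>2$ the
assumption \eqref{slow} implies \eqref{suitable}, which by (MSA) contradicts
$E\in\DD_{B,\lambda}$.

Fix $\gamma$ as in Lemma~\ref{lemweak} and $\theta>0$. Let $D$ be given by
Lemma~\ref{lemboost} for $\theta'=4\theta+20$. Put
$$\tau=T^{-\theta'},\qquad\eta=T^{-1+2\gamma},\qquad r=2D\ell,$$
and let $L$ be the largest element of $\mathbb L$ with $L\le3D\ell$. For large
$T$ we have $r+2<L-\varrho-3$ and $L\le T$. If
$q>\frac{1-4\gamma}{1-2\gamma}$, then $\eta^qL^2\to0$. So by (W) and the last two
lemmas, with probability tending to $1$ along the sequence, \eqref{strong} holds
and $R=(H_L-E)^{-1}$ satisfies $\norm R\le\frac1{2\eta}$. We work on this event.

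Let $\phi=P_{L/3}\phi$ be a unit vector; note that $\phi=F_D\phi$. Set
$$\psi=G_S\phi,\qquad\xi=\int_0^SG_s\phi\di s,\qquad\zeta=h\xi .$$
By the spectral theorem $h\zeta=\phi-\psi$, the norms of $\psi$, $h\psi$ and
$h\zeta$ are at most $1$, and $\norm\zeta\le S$. By \eqref{strong},
$\norm{\bar P_r\psi}\le\tau$ and $\norm{\bar P_r\xi}\le S\tau$. Let
$\Psi=1-\Phi_{r,r+1}$. The function $h\Psi\zeta$ vanishes on $\Lambda_r$, and by
\eqref{cacc} its norm is at most $CS$. Hence
$$\norm{\bar P_{r+1}\zeta}^2\le\la\zeta,\Psi\zeta\ra=\la\xi,h\Psi\zeta\ra
\le CS^2\tau .$$
With $\Phi=\Phi_{r+1,r+2}$, it now follows from \eqref{cacc} that
\begin{equation}\label{commsmall}
\norm{[H,\Phi]\psi}+\norm{[H,\Phi]\zeta}\le CT^2\tau^{1/4}.
\end{equation}

Next we show that $\psi$ is small. Since $S\eta^2=T^{2\gamma}$, the spectral
theorem gives $\norm{h\psi}\le\eta\norm\psi+\e^{-T^{2\gamma}}$. Therefore
$$2\eta(\norm\psi-\tau)\le2\eta\norm{\Phi\psi}\le\norm{(H_L-E)\Phi\psi}
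\le\eta\norm\psi+\e^{-T^{2\gamma}}+CT^2\tau^{1/4},$$
and so $\norm\psi\le CT^3\tau^{1/4}$. Finally,
$(H_L-E)\Phi\zeta=\phi-\Phi\psi+[H,\Phi]\zeta$ and $\Gamma_L\Phi=0$. Thus, for
large $T$,
$$\norm{\Gamma_LR\phi}\le\norm R\bigl(\norm\psi+\norm{[H,\Phi]\zeta}\bigr)
\le CT^4\tau^{1/4}=CT^{-\theta-1}\le L^{-\theta}.$$
This proves \eqref{suitable}.
\end{proof}

\begin{remark}
The magnetic field played no role. For an Anderson Hamiltonian on $\R^d$,
$d\ge2$, with properties (MSA) and (W) (with $L^d$ in place of $L^2$), the same
proof with $\ell=T^{\frac1d-2\gamma}$ and small $\gamma$ gives the rate
$T^{\frac pd-1-\eps}$. So the bound $\frac1{2d}$ of \cite{GK3} can be replaced by
$\frac1d$.
\end{remark}

\section{The applicability of the multiscale analysis}\label{sectmsa}

For Theorems~\ref{thmhigh} and \ref{thmlow} we must know how the starting scale
of the multiscale analysis depends on the parameters. Criteria of this kind are
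given in \cite{GK2}. We prove one suited to our purposes, by the single energy
method of \cite{FS,DK}.

Fix a reference value $\omega_*\in[-M_1,M_2]$. For $x\in\Z^2$ and integers
$L\ge\delta_u$ define, on $\mathrm L^2(\R^2)$,
$$H_*=H_B+\lambda\omega_*W,\qquad
H^{x,L}=H_*+\lambda\sum_{j\in\Lambda_{3L}(x)}(\omega_j-\omega_*)u_j .$$
The potential of $H^{x,L}$ agrees with that of $H$ on $\Lambda_{2L}(x)$, and is
bounded by $\mu=\lambda(M_1+M_2)$. Throughout this section $E$ satisfies
$$\dist(E,\sigma(H_*))\ge g>0,$$
and $\Ec=1+|E|+\mu$. By \eqref{cacc} there is an absolute constant $C_1\ge1$ such
that, with $\kappa=C_1\Ec^{1/2}$,
\begin{equation}\label{cacc2}
\norm{[H,\Phi_{r,r'}]\psi}\le\frac\kappa{r'-r}\norm{(P_{r'}-P_r)\psi}
\end{equation}
whenever $\psi\in\D(H_B)$ and $(H^{0,L}-E)\psi=0$ on
$\Lambda_{r'}\setminus\Lambda_r$.

\begin{lemma}\label{lemwegner}
There is an absolute constant $C_2$ such that for $0<\eta\le\frac g2$,
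$$\P\{\dist(E,\sigma(H^{0,L}))<\eta\}\le Q_0L^4\eta,\qquad
Q_0=C_2\,\lambda^{-1}\norm\rho_\infty\,\bar u\,\Ec\,(\mu/g)^6 .$$
\end{lemma}

\begin{proof}
Let $I=\,]E-\eta,E+\eta[$ and $W_L=\sum_{j\in\Lambda_{3L}}u_j\le1$. As
$H^{0,L}-H_*$ is relatively compact, the spectrum of $H^{0,L}$ in $I$ is
discrete. Suppose $\psi$ is a normalized eigenfunction with eigenvalue $E'\in I$.
Then $\frac g2\le\norm{(H_*-E')\psi}\le\mu\norm{W_L\psi}$. Hence
$\la\psi,W_L\psi\ra\ge c_0:=(g/2\mu)^2$. Also $\eta\le\mu$, so
$\norm{H_B\psi}\le2\Ec$. Let $\Pi$ be the spectral projection of $H_B$ on
$[0,4\Ec/c_0]$. Then $\norm{(1-\Pi)\psi}\le c_0/2$, so
$\norm{\Pi W_L\psi}\ge c_0/2$. The probability in question is therefore at most
$$4c_0^{-2}\,\E\,\norm{\Pi W_L\chi_I(H^{0,L})}_2^2\le
4c_0^{-2}\,9L^2\sum_{j\in\Lambda_{3L}}\E\,\norm{\Pi u_j\chi_I(H^{0,L})}_2^2 .$$
Spectral averaging in $\omega_j$ \cite[Section~4]{CH} gives
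$$\E\{u_j^{1/2}\chi_I(H^{0,L})u_j^{1/2}\}\le\lambda^{-1}\norm\rho_\infty|I| .$$
So each term of the sum is at most
$2\eta\lambda^{-1}\norm\rho_\infty\norm{\Pi u_j^{1/2}}_2^2$. Since $B_m\ge mB$, we
have $\norm{\Pi u_j^{1/2}}_2^2\le\frac{\bar u}{2\pi}\cdot\frac{4\Ec}{c_0}$, and
the lemma follows.
\end{proof}

Set $Q=\max\{Q_0,2/g,\kappa\}$. With $Q$ in place of $Q_0$, the lemma holds for
all $\eta>0$.

\begin{proposition}\label{propcrit}
There is an absolute constant $C_3$ with the following property. If for some
$\eta\in\,]0,\kappa]$ and some integer $L\ge\delta_u$,
\begin{equation}\label{criterion}
L\eta\ge C_3\,\kappa\log(2QL)\qquad\text{and}\qquad
\P\{\dist(E,\sigma(H^{0,L}))<\eta\}\le10^{-5},
\end{equation}
then $E\in\DL_{B,\lambda}$.
\end{proposition}

\begin{proof}
For an integer $l\ge\delta_u$ and $x\in\Z^2$ let
$\Phi=\Phi_{2l-1,2l}(\cdot-x)$ and
$$\alpha(x,l)=\norm{[H,\Phi](H^{x,l}-E)^{-1}\chi_{x,l}},$$
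with $\alpha(x,l)=\infty$ if $E\in\sigma(H^{x,l})$. This random variable depends
only on the $\omega_j$ with $j\in\Lambda_{3l}(x)$, and its law does not depend on
$x$. We record two facts. First, if $\alpha(x,l)<\infty$, $\psi\in\D(H_B)$ and
$(H-E)\psi=0$ on $\Lambda_{2l}(x)$, then
\begin{equation}\label{interior}
\norm{\chi_{x,l}\psi}\le\alpha(x,l)\norm{\chi_{x,2l}\psi}.
\end{equation}
Indeed, with $f=(H^{x,l}-E)^{-1}\chi_{x,l}\psi$ we have
$$0=\la\psi,(H^{x,l}-E)\Phi f\ra=\norm{\chi_{x,l}\psi}^2+\la\psi,[H,\Phi]f\ra .$$
Second, let $R_l=(H^{0,l}-E)^{-1}$ and $\psi=R_lP_l\phi$ with $\norm\phi=1$. If
$l\le r\le r'-1$, then $(1-\Phi_{r,r'})\psi=-R_l[H,\Phi_{r,r'}]\psi$. So
\eqref{cacc2} gives
\begin{equation}\label{exterior}
\norm{\bar P_{r'}\psi}\le\frac{\kappa\norm{R_l}}{r'-r}\norm{(P_{r'}-P_r)\psi},
\qquad\alpha(0,l)\le\kappa\sup_\phi\norm{\bar P_{2l-1}\psi}.
\end{equation}

Let $c_1>0$ be a small absolute constant, fixed below, and set
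$$L_k=16^kL,\qquad a_0=c_1(QL)^{-24},\qquad a_{k+1}=a_k^{3/2},\qquad
p_k=\P\{\alpha(0,L_k)>a_k\}.$$
If $\norm{R_L}\le1/\eta$, then by \eqref{exterior} the norm
$\norm{\bar P_r\psi}$ is at least halved each time $r\ge L$ increases by
$2\kappa/\eta$. Hence $\alpha(0,L)\le3\kappa\eta^{-1}2^{-L\eta/2\kappa}$. By
\eqref{criterion} this is at most $a_0$ if $C_3$ is large, depending only on
$c_1$. Thus $p_0\le10^{-5}$.

We pass from $l=L_k$ to $L_{k+1}=16l$. For $i\in\{9,12,15\}$, call $i$ good if
$\alpha(x,l)\le a_k$ at all $8i$ points $x\in l\Z^2$ with $|x|_\infty=il$. These
three events are independent, so at least two indices are good outside an event
of probability $3(120p_k)^2$. Let $\psi=R_{16l}P_{16l}\phi$. For $x$ as above,
$\Lambda_{2l}(x)$ lies in $\Lambda_{32l}\setminus\Lambda_{(2i-2)l}$, where
$(H-E)\psi=0$, and these squares overlap at most four times. The squares
$\Lambda_l(x)$ tile $\Lambda_{(2i+1)l}\setminus\Lambda_{(2i-1)l}$. If $i$ is
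good, \eqref{interior} and \eqref{exterior} therefore give
$$\norm{\bar P_{(2i+1)l}\psi}\le\frac{\kappa\norm{R_{16l}}}{2l}\cdot
2a_k\norm{\bar P_{(2i-2)l}\psi}\le
\kappa\norm{R_{16l}}\,a_k\norm{\bar P_{(2i-2)l}\psi}.$$
With two good indices we obtain
$\alpha(0,16l)\le a_k^2(\kappa\norm{R_{16l}})^3$. This is at most $a_{k+1}$ if
$\norm{R_{16l}}\le(Qa_k^{1/6})^{-1}$. By Lemma~\ref{lemwegner},
$$p_{k+1}\le3(120p_k)^2+e_k,\qquad e_k=Q^2L_{k+1}^4a_k^{1/6}.$$
We have $e_0\le16^4c_1^{1/6}$ and $e_{k+1}/e_k\le16^4c_1^{1/12}$, so we can fix
$c_1$ such that $e_k\le2^{-k-1}10^{-5}$. By induction $p_k\le10^{-5}$ and
$p_{k+1}\le\frac12p_k+e_k$. Hence $p_k\to0$.

Finally, let $L'$ be the largest element of $\mathbb L$ with $L'\le3L_k$, where
$k$ is large. Applying \eqref{interior} to
$\Phi_{2L_k,2L_k+1}(H_{L'}-E)^{-1}\Gamma_{L'}\phi$ gives
$$\norm{P_{L'/3}(H_{L'}-E)^{-1}\Gamma_{L'}}\le
\alpha(0,L_k)\norm{(H_{L'}-E)^{-1}}.$$
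By (W) with $q=\frac12$, the right side is at most $a_k(L')^5$ with probability
tending to $1$. Since $a_k$ decays faster than any power of $L_k$,
\eqref{suitable} holds for every $\theta$, and (MSA) applies.
\end{proof}

\section{The high energy limit}\label{secthigh}

In this section we prove Theorem~\ref{thmhigh} and Corollary~\ref{coredge}.
Constants may depend on $B$, $\lambda$, $u$ and $\rho$, but not on $n$. We use
the following property of the Hall conductance $\sigma_H$.

\begin{propHC}
On the set $\{(B,\lambda,E);\ B>0,\ \lambda\ge0,\ E\in\DL_{B,\lambda}\}$ the Hall
conductance is defined, integer valued, and constant on connected components
\cite[Theorem~2.4]{GKS2}. Moreover, $\sigma_H(B,0,E)=n$ for $B_n<E<B_{n+1}$
\cite{ASS,BES}.
\end{propHC}

The effect of a potential between $B_n$ and $B_{n+1}$ is controlled by the
contraction
$$K_n=\sum_{m\ge1}|2(m-n)-1|^{-1/2}\,\Pi_m .$$

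\begin{lemma}\label{lemBS}
Let $0<\eps\le B$ and $e\in[B_n+\eps,B_{n+1}-\eps]$. If $Y$ is a bounded real
potential with $\norm{K_nYK_n}\le\frac\eps2$, then
$\dist(e,\sigma(H_B+Y))\ge\frac\eps2$.
\end{lemma}

\begin{proof}
We have $|B_m-e|\ge\eps|2(m-n)-1|$ for all $m$. So $K=|H_B-e|^{-1/2}$ satisfies
$\norm K^2\le1/\eps$ and $\norm{KYK}\le\frac12$. For $f\in\D(H_B)$,
$$K(H_B+Y-e)f=\bigl(\operatorname{sgn}(H_B-e)+KYK\bigr)K^{-1}f ,$$
and hence $\norm{(H_B+Y-e)f}\ge\frac12\norm K^{-2}\norm f\ge\frac\eps2\norm f$.
\end{proof}

We estimate the periodic and the random parts of the potential separately. Let
$\widetilde W=W-\bar u$. This function is $\Z^2$-periodic, has mean zero, and is
bounded by $1$.

\begin{lemma}\label{lemper}
$\norm{K_n\widetilde WK_n}\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
The part of $K_n$ with $|m-n|>J$ has norm at most $J^{-1/2}$. So it suffices to
show that $\norm{\Pi_{m+1}\widetilde W\Pi_{m+1+j}}\to0$ as $m\to\infty$, for each
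fixed $j\ge0$. Write $H_B$ as the identity tensored with a harmonic oscillator.
Then $\e^{ik\cdot x}$ is a unitary operator tensored with a displacement
operator, and the formula for the matrix elements of the latter \cite{CG} gives
$$\norm{\Pi_{m+1}\e^{ik\cdot x}\Pi_{m+1+j}}=l_m(k):=
\bigl|\mathcal L^j_m\bigl(\tfrac{|k|^2}{2B}\bigr)\bigr| ,$$
where $\mathcal L_m^j(t)=(m!/(m+j)!)^{1/2}\,t^{j/2}\e^{-t/2}L_m^j(t)$ is the
normalized Laguerre function. Let $w_k$, $k\in2\pi\Z^2\setminus\{0\}$, be the
Fourier coefficients of $\widetilde W$. Its Fej\'er means converge to it strongly
as multiplication operators, so
\begin{equation}\label{fourier}
\norm{\Pi_{m+1}\widetilde W\Pi_{m+1+j}}\le\sum_{k\ne0}|w_k|\,l_m(k).
\end{equation}
Put $N=4m+2j+2$. The standard bounds on Laguerre functions
\cite[Lemma~1.5.3]{Th} imply, with constants depending on $j$,
$$|\mathcal L_m^j(t)|^2\le
\begin{cases}Ct^{-1/2}(1+|N-t|)^{-1/2},&1/N\le t\le3N/2,\\
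C\e^{-ct},&t\ge3N/2 .\end{cases}$$
In particular $l_m(k)\to0$ for each $k\neq0$. With $R=(2BN)^{1/2}$ and $m$ large,
the first bound reads $l_m(k)^2\le C|k|^{-1}(1+R\,|R-|k||)^{-1/2}$. The annulus
$i\le|k|<i+1$ contains at most $Ci$ points of $2\pi\Z^2\setminus\{0\}$, so
$$\sum_{k\ne0}l_m(k)^2\le C+C\sum_{1\le i\le2R}
\bigl(1+R\dist(R,[i,i+1])\bigr)^{-1/2}\le C .$$
Thus $l_m\to0$ weakly in $\ell^2$. Since $(w_k)\in\ell^2$, the right side of
\eqref{fourier} tends to $0$.
\end{proof}

\begin{lemma}\label{lemrand}
For $r,L\in\N$ and $n\ge2$,
$$\E\,\Bigl\lVert\sum_{j\in\Lambda_{3L}}(\omega_j-\bar\omega)K_nu_jK_n
\Bigr\rVert^{2r}\le C_rL^2\bigl(n^{-1/2}\log n\bigr)^{r-1}.$$
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{smoothing}
\norm{u_j^{1/2}\Pi_m}^2\le Cm^{-1/2}.
\end{equation}
(For related $\mathrm L^p$ bounds see \cite{KR}.) By covariance we may take
$j=0$. Let $a(x)=\la x\ra$, denote its partial derivatives by subscripts, and let
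$A=\sum_i(a_iD_i+D_ia_i)$. Using $[D_1,D_2]=-iB$ we find
$$i[H_B,A]=4\sum_{i,k}D_ia_{ik}D_k-\Delta^2a-4B(a_1D_2-a_2D_1).$$
Here $|\nabla a|\le1$, $\Delta^2a$ is bounded, and the Hessian of $a$ is at least
$w=\la x\ra^{-3}$. Let $\psi\in\Ran\Pi_m$ be a normalized Schwartz function; such
functions are dense in the unit sphere of $\Ran\Pi_m$. The commutator has
expectation zero in $\psi$, and $\norm{\Db\psi}=B_m^{1/2}$. Hence
$\int w|\Db\psi|^2\le Cm^{1/2}$. By \eqref{parts},
$B_m\int w|\psi|^2\le Cm^{1/2}$, and \eqref{smoothing} follows since $u\le Cw$.

The operators $A_j=K_nu_jK_n$ are nonnegative, with $\sum_jA_j\le1$. By
\eqref{smoothing},
$$\norm{A_j}=\norm{u_j^{1/2}K_n^2u_j^{1/2}}\le
C\sum_{m\ge1}\frac{m^{-1/2}}{|2(m-n)-1|}\le Cn^{-1/2}\log n ,$$
so $\norm{\sum_jA_j^2}\le Cn^{-1/2}\log n$. Also,
$$\tr A_j^2\le\norm{u_j^{1/2}K_n^2}_2^2=\frac{B\bar u}{2\pi}
\sum_{m\ge1}|2(m-n)-1|^{-2}\le C .$$
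The noncommutative Khintchine inequality \cite{LP} states that
$\E\tr(\sum s_jX_j)^{2r}\le C_r\tr(\sum X_j^2)^r$ for independent random signs
$s_j$ and finitely many self-adjoint operators $X_j$ of Schatten class $2r$. Let
$\omega'$ be an independent copy of $\omega$. By Jensen's inequality and
symmetry, with all sums over $j\in\Lambda_{3L}$,
\begin{align*}
\E\tr\Bigl(\sum(\omega_j-\bar\omega)A_j\Bigr)^{2r}
&\le\E\tr\Bigl(\sum s_j(\omega_j-\omega_j')A_j\Bigr)^{2r}\\
&\le C_r(M_1+M_2)^{2r}\Bigl\lVert\sum A_j^2\Bigr\rVert^{r-1}\sum\tr A_j^2 .
\end{align*}
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmhigh}]
Fix $\alpha\in\,]0,\frac14[$ and set
$$\eps_n=\max\bigl\{n^{-\alpha},\
4\lambda|\bar\omega|\,\norm{K_n\widetilde WK_n}\bigr\},$$
which tends to $0$ by Lemma~\ref{lemper}. We claim that for all large $n$,
\begin{equation}\label{path}
E:=e+\lambda'\bar v\in\DL_{B,\lambda'}\quad\text{for all }
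\lambda'\in[0,\lambda]\text{ and }e\in[B_n+\eps_n,B_{n+1}-\eps_n].
\end{equation}
If $\lambda'(M_1+M_2)<\eps_n$, then $E$ is not in the spectrum, because
$|V_\omega-\bar v|\le M_1+M_2$. Otherwise $\lambda'\ge cn^{-\alpha}$, and we apply
Proposition~\ref{propcrit} at disorder $\lambda'$ with
$$\omega_*=\bar\omega,\qquad g=\eta=\tfrac12\eps_n,\qquad L=n .$$
Since $H_*-E=H_B+\lambda'\bar\omega\widetilde W-e$, Lemma~\ref{lemBS} shows that
this value of $g$ is allowed. We have $1\le\kappa\le Cn^{1/2}$ and $Q\le Cn^3$,
while $L\eta/\kappa\ge cn^{\frac12-\alpha}$. So the first condition in
\eqref{criterion} holds for large $n$. By Lemma~\ref{lemBS} again,
$\dist(E,\sigma(H^{0,L}))\ge\eta$ unless
$$\lambda\Bigl\lVert\sum_{j\in\Lambda_{3L}}(\omega_j-\bar\omega)K_nu_jK_n
\Bigr\rVert>\tfrac14\eps_n .$$
By Lemma~\ref{lemrand}, this event has probability at most
$C_rn^{2+2r\alpha}(n^{-1/2}\log n)^{r-1}$. As $\alpha<\frac14$, the bound tends
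to $0$ for a fixed large $r$. All estimates are uniform in $\lambda'$ and $e$, so
\eqref{path} is proved.

The points $(B,\lambda',e+\lambda'\bar v)$ in \eqref{path} form a connected set
containing $(B,0,2nB)$. Thus (i) follows from (HC). The Hall conductance equals
$n-1$ at the left endpoint of $I_n$ and $n$ at the right endpoint. By (HC), $I_n$
cannot be contained in $\DL_{B,\lambda}$, which is (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coredge}]
The set $\DD_{B,\lambda}$ is closed and the endpoints of $I_n$ lie in
$\DL_{B,\lambda}$, so it suffices to show that $I_n\subset\Sigma_{B,\lambda}$.
For $t\in\supp\rho$ we have
$\sigma(H_B+\lambda tW)\subset\Sigma_{B,\lambda}$. This is the usual Weyl
sequence argument \cite{KM}: almost surely there are arbitrarily large squares on
which all $\omega_j$ are arbitrarily close to $t$.

Choose $\delta>0$ with $[\bar\omega-\delta,\bar\omega+\delta]\subset\supp\rho$,
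and $0<\eps<\min\{B,\frac12\lambda\delta\bar u\}$. By Lemmas~\ref{lemBS} and
\ref{lemper}, for large $n$ the points $B_n\pm\eps$ lie outside
$\sigma(H_B+\lambda t\widetilde W)$ for all $t\in[-M_1,M_2]$. The spectral
projection on $[B_n-\eps,B_n+\eps]$ is then norm continuous in $t$, and it is
nonzero because it is so at $t=0$. Hence the largest point $f(t)$ of the spectrum
in this interval exists and is continuous in $t$. For $|t-\bar\omega|\le\delta$
we have $f(t)+\lambda t\bar u\in\Sigma_{B,\lambda}$. By the intermediate value
theorem these energies cover $[c_n-\eps,c_n+\eps]$, which contains $I_n$ for
large $n$.
\end{proof}

\section{Localization of the low Landau bands}\label{sectlow}

\begin{proof}[Proof of Theorem~\ref{thmlow}]
We use narrow, deep wells. For small $r>0$ let $u=\chi_{0,r}$ and
$\lambda=r^{-2}$, and let the $\omega_j$ be uniform on $[-1,-\frac12]$, with
$M_1=1$ and $M_2=0$. Assume $B\le1$. Note that $H\ge-r^{-2}$.

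We first find a spectral gap. In two dimensions an attractive well always binds,
so there is a normalized $f\ge0$ in $C_c^\infty(\R^2)$ with
$$\norm{\nabla f}^2-\tfrac12\int_{\Lambda_1}f^2=-4c_2<0 .$$
For small $r$, the function $f_r=r^{-1}f(\cdot/r)$ is supported in $\Lambda_1$.
The quadratic form of $H$ is $q(\psi)=\sum_jq_j(U_j^*\psi)$, where
$$q_j(\phi)=\int_{\Lambda_1}|\Db\phi|^2+r^{-2}\omega_j\int_{\Lambda_r}|\phi|^2 .$$
Since $f_r$ is real and $|\mathbf A|\le B$ on $\Lambda_1$, we have
$q_j(f_r)\le1-4c_2r^{-2}\le-3c_2r^{-2}$ for small $r$. If instead
$\int_{\Lambda_r}\phi=0$, the Poincar\'e inequality gives
$$r^{-2}\int_{\Lambda_r}|\phi|^2\le\pi^{-2}\int_{\Lambda_1}|\nabla\phi|^2,\qquad
\int_{\Lambda_1}|\phi|^2\le C_r\int_{\Lambda_1}|\nabla\phi|^2 .$$
Since $|\Db\phi|^2\ge\frac12|\nabla\phi|^2-B^2|\phi|^2$ on $\Lambda_1$, there is
$b=b(r)\in\,]0,1]$ such that $q_j(\phi)\ge2b\int_{\Lambda_1}|\phi|^2$ for all
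such $\phi$ and all $B\le b$.

As $\int_{\Lambda_r}f_r>0$, each $\psi\in\D(H)$ can be written as
$\psi_-+\psi_+$, where $\psi_-$ is a square summable combination of the $U_jf_r$
and $\int_{\Lambda_r}U_j^*\psi_+=0$ for all $j$. For $-3c_2r^{-2}<E<2b$ we get,
with some $c_E>0$,
\begin{align*}
\re\la\psi_+-\psi_-,(H-E)\psi\ra
&=\bigl(q(\psi_+)-E\norm{\psi_+}^2\bigr)-\bigl(q(\psi_-)-E\norm{\psi_-}^2\bigr)\\
&\ge c_E\bigl(\norm{\psi_+}^2+\norm{\psi_-}^2\bigr)
\ge c_E\norm{\psi_+-\psi_-}\,\norm\psi .
\end{align*}
Thus $\norm{(H-E)\psi}\ge c_E\norm\psi$, and $E$ is not in the spectrum.

It remains to treat $E\in[-r^{-2},-3c_2r^{-2}]$. We apply
Proposition~\ref{propcrit} with $\omega_*=0$, so that $H_*=H_B\ge0$, and with
$g=3c_2r^{-2}$. Here $\mu=r^{-2}$, $\bar u=r^2$ and $\Ec\le3r^{-2}$. Hence
$Q_0\le Cr^2$ and $\kappa\le Q\le C/r$, with $C$ independent of $r$, $B$ and $E$.
Take $\eta=\kappa$ and $L=\lceil r^{-1/8}\rceil$. For small $r$ the first
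condition in \eqref{criterion} holds, and $\eta\le g/2$. The second condition
then follows from Lemma~\ref{lemwegner}, since $Q_0L^4\eta\le Cr^{1/2}$. Fixing a
small $r$, we conclude that $]-\infty,b]\subset\DL_{B,\lambda}$ for all $B\le b$.
\end{proof}

\end{document}
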